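# Finite time blow-up for the dissipative generalized SQG equations in the fully quasilinear regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the generalized surface quasi-geostrophic equation on $\mathbb R^2$ with singular velocity of order $\beta-1\in(0,1)$ and dissipation of order $\kappa$. For every $0<\kappa<\beta-1$ we construct a solution with Schwartz initial data that blows up in finite time, driven by a force with $f\in L^1_tH^m_x$ for all $m$. The force is bounded in time when $\kappa<(\beta-1)/2$. The critical norms and the velocity gradient diverge, while the scalar stays bounded in $C^{1,\alpha}$. For $\kappa>\beta-1$ no singularity of this kind exists. The singularity is produced by a cascade of three-wave interactions, each selected by a small, rapidly oscillating large-scale gradient.

**Keywords:** generalized SQG equation, supercritical dissipation, finite time blow-up, resonant triads, averaging, commutator estimates

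## 1. Introduction

This paper concerns the forced dissipative generalized surface quasi-geostrophic (gSQG) equation

$$
\partial_t\theta+\nu\Lambda^\kappa\theta+u\cdot\nabla\theta=f,\qquad u=\nabla^\perp\Lambda^{\beta-2}\theta,\qquad x\in\mathbb R^2, \tag{1.1}
$$

where $\Lambda=(-\Delta)^{1/2}$, $\nu>0$ and $1<\beta<2$. The sign of $u$ can be reversed by replacing $(\theta,f)$ with $(-\theta,-f)$. The scaling-critical Sobolev exponent is $\sigma_c=1+\beta-\kappa$, and the critical Hölder exponent is $\beta-\kappa$.

For $f=0$, global regularity is known on the line $\kappa=\beta$; see [5, 14] for SQG ($\beta=1$) and [9, 18] for other $\beta$. The inviscid local theory for $\beta>1$ is due to [6]. Jolly, Kumar and Martinez [13] proved local existence, uniqueness and Gevrey smoothing in $H^{\sigma_c}$ for $0<\kappa<1$. They singled out the regime $\kappa<\beta-1$, in which the velocity is of higher order than the dissipation, and called it fully quasilinear. They listed global regularity for $\kappa<\beta$ as an open problem, and it is still described as open in [16].

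The singularities known to us in this family are inviscid. They include blow-up on the half-plane [15, 23], infinite energy solutions [12], forced blow-up in a Sobolev well-posedness class [4], and Silvestre's recent blow-up theorem for SQG on the torus [20]. For other fluid equations, the layer method of Córdoba and Martínez-Zoroa gave blow-up for the porous media equation with a source that is smooth in space and bounded in time [10]. That source was later made jointly smooth [2] and then removed [22]. Forced blow-up with dissipation is known for the hypodissipative Navier–Stokes equations [11] and for Navier–Stokes itself [19].

We prove blow-up for (1.1) throughout the fully quasilinear regime, with a force that is smooth in space (Theorem 3.1). In the porous media constructions, a smooth background amplifies waves of arbitrarily high frequency. That mechanism is not available here: a background gradient $G$ acts on a wave through the skew-adjoint operator $G\cdot\nabla^\perp\Lambda^{\beta-2}$, whose dispersive role is studied in [7]. We use this operator as a control.

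At frequency $\lambda$, a gradient of size one produces oscillation at the rate $\lambda^{\beta-1}$. This beats the dissipation exactly when $\kappa<\beta-1$. By varying $G$ in time we can therefore average out the nonlinearity, except for one chosen triad. In that triad a wave packet amplifies a superpolynomially small seed and passes a fixed fraction of its amplitude to a higher frequency. A short pulse of $G$ then moves the new packet away from the old ones, and the process repeats.

Several ideas are borrowed. Successive amplification of small seeds comes from [10]. Resonant triads of Rossby waves are classical [17]. Rapidly oscillating low-mode controls were used for fluid equations by Agrachev and Sarychev [1]. Programmed frequency cascades appear in [8] and [21]. Our Fourier weight is a variant of the Gevrey weight of Foias and Temam used in [13], and its commutator estimate rests on the cancellation found in [6].

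Sections 2 and 3 contain the preliminaries and the statements. Section 4 proves the commutator estimates, and Section 5 introduces and estimates an auxiliary system. The theorems are proved in Sections 6 and 7.

## 2. Mathematical Preliminaries

Put $\gamma=\beta-1$, $s=2-\beta$ and $u[\phi]=\nabla^\perp\Lambda^{-s}\phi$. We identify $\mathbb R^2$ with $\mathbb C$, and Fourier multipliers with their symbols. The *spectrum* of a function is the support of its Fourier transform. The multiplier $S_\mu$ is smooth and radial, takes values in $[0,1]$, equals $1$ for $|\xi|\le\mu$ and vanishes for $|\xi|\ge2\mu$.

### 2.1. The nonlinearity

Let $\mathcal B(\phi,\psi)=u[\phi]\cdot\nabla\psi+u[\psi]\cdot\nabla\phi$, so that $u\cdot\nabla\theta=\frac12\mathcal B(\theta,\theta)$. Its symbol is

$$b(\xi,\eta)=(\xi\wedge\eta)(|\eta|^{-s}-|\xi|^{-s}).$$

Define

$$\Omega(\xi)=\xi|\xi|^{-s},\qquad D(\xi,\eta)=\Omega(\xi+\eta)-\Omega(\xi)-\Omega(\eta).$$

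The *detuning* $D$ is a symmetric function of the triad $(\xi,\eta,-\xi-\eta)$. If $\mathsf m$ is the length of the shortest leg, then

$$b=-(\xi+\eta)\wedge D,\qquad |D|\le C\mathsf m^\gamma. \tag{2.1}$$

Moreover, $|D|\ge\mathsf m^\gamma/2$ whenever $\mathsf m$ is less than a small fixed multiple of the longest leg.

Let $\mathcal R=\nabla\Lambda^{-s}$ and $E_a=e^{-a\cdot\mathcal R}$ for $a\in\mathbb R^2$. The operator $E_{-a}\mathcal B(E_a\,\cdot,E_a\,\cdot)$ has symbol $be^{ia\cdot D}$. Set

$$\ell(\phi)=\big(u[\phi](0),\nabla\phi(0)\big),\qquad \mathcal A_\phi\psi=u[\phi](0)\cdot\nabla\psi+\nabla\phi(0)\cdot u[\psi].$$

If $\ell(\phi)=(0,G^\perp)$, then $\mathcal A_\phi=G\cdot\mathcal R$. In general,

$$|\mathcal B(\phi,\psi)-\mathcal A_\phi\psi|\le|x|\big(\|\nabla u[\phi]\|_\infty|\nabla\psi|+\|\nabla^2\phi\|_\infty|u[\psi]|\big). \tag{2.2}$$

The four components of $\ell$ are linearly independent. Fix real Schwartz functions $\chi_1,\dots,\chi_4$ dual to them, with spectra in $\{1\le|\xi|\le2\}$.

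### 2.2. A triad

We use the triad $(1,z-1,-z)$, with detuning $D_0(z)=\Omega(z)-\Omega(1)-\Omega(z-1)$. The next lemma is proved in Appendix A.

**Lemma 2.1.** *For almost every $z\in\mathbb C$ the following holds. Let $p_1,p_2,p_3$ be integer Laurent polynomials with sum zero, where $p_1$ has the form $\pm z^i$ or $\pm z^i(z-1)$. If $\sum_j\Omega(p_j(z))=\pm D_0(z)$, then $(p_j)$ is a permutation of $\pm(1,z-1,-z)$.*

Fix such a $z$, transcendental, close to $3/2$, and with $\operatorname{Im}z<0$. Put $\rho=|z|$ and

$$c_H=|z-1|^{-s}-1,\quad c_L=1-\rho^{-s},\quad e_H=\Big(\frac{c_H}{c_H+c_L}\Big)^{1/2},\quad e_L=\Big(\frac{c_L}{c_H+c_L}\Big)^{1/2}.$$

At $z=3/2$ we have $c_H>c_L>0$, and $\nabla\Omega(k)=|k|^{-s}\operatorname{diag}(\gamma,1)$ for real $k$. We may therefore assume that $e_H>1/\rho$, that $D_0\neq0$, and that the pairwise differences of $\nabla\Omega(1)$, $\nabla\Omega(z-1)$, $\nabla\Omega(z)$ are invertible.

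Take three plane waves with wave vectors $z^n(1,z-1,z)$ and amplitudes $\rho^{-nh}(P,e_LL,e_HH)$, and keep only their mutual interaction. In the time variable $|\operatorname{Im}z|\sqrt{c_Hc_L}\,\rho^{n(\beta-h)}t$ we obtain

$$P'=-H\bar L,\qquad L'=H\bar P,\qquad H'=PL. \tag{2.3}$$

Let $\Sigma_N$ be the set of sums of at most $N$ numbers $\pm z^i$ with $i\le1$. Define $\Sigma_N'$ in the same way with $i\le0$. Let

$$\mathcal K=\{0,\pm z\}\cup\{\pm z^i,\ \pm z^i(z-1): i\le0\}.$$

These sets are compact. Call the permutations of $\pm(1,z-1,-z)$ the *main triads*. Fix $\epsilon_0>0$ so small that each of their legs is the only point of $\mathcal K$ within distance $10\epsilon_0$ of it. By the invertibility above, we can also arrange that, within $\epsilon_0$ of a main triad $(\xi_0,\eta_0,-\xi_0-\eta_0)$,

$$|\xi-\xi_0|\le C_*\big(|D(\xi,\eta)-D(\xi_0,\eta_0)|+|\eta-\eta_0|\big). \tag{2.4}$$

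Compactness, transcendence and Lemma 2.1 give the following.

**Corollary 2.2.** *For every $N$ there is $\mathsf g_N>0$ such that:*

1. *$z$ and $z-1$ are at distance at least $3\mathsf g_N$ from $\Sigma_N'$;*
2. *if $\xi$ is within $\mathsf g_N$ of $\Sigma_N$, $\eta$ is within $\mathsf g_N$ of $\mathcal K$, and $D(\xi,\eta)$ is within $\mathsf g_N$ of $\pm D_0$, then $(\xi,\eta,-\xi-\eta)$ is within $\epsilon_0$ of a main triad.*

### 2.3. Two cutoffs

Fix an even $g^1\in C_c^\infty(\mathbb R^2)$ with $0\le g^1\le1$ and $g^1=1$ near $0$. There are an even $g^0\in C_c^\infty$ with $g^0(0)=1$, and a constant $\varsigma>0$, such that

$$\check g^0\ge2\varsigma|\check g^1|. \tag{2.5}$$

To find $\check g^0$, convolve $\sup_{|y|\le1}|\check g^1(\cdot+y)|$ with a nonnegative even Schwartz function that has compact spectrum and is positive on the unit disc, and then normalize. Put $\varsigma_0=\varsigma|\operatorname{Im}z|\sqrt{c_Hc_L}$.

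## 3. Statements of Main Results

**Theorem 3.1.** *Let $1<\beta<2$, $0<\kappa<\beta-1$ and $\nu>0$. Let $0<\alpha<\beta-1-\kappa$, and let $q\in[1,\infty]$ satisfy $(2-1/q)\kappa<\beta-1$. There exist $T<\infty$, a Schwartz function $\theta_0$, a force*

$$f\in\bigcap_{m\ge0}L^q(0,T;H^m),$$

*and a solution $\theta\in\bigcap_mC([0,T);H^m)$ of (1.1) with $\theta(0)=\theta_0$, such that*

$$\sup_{t<T}\|\theta(t)\|_{C^{1,\alpha}}<\infty,$$

*while, as $t\to T$,*

$$\|\nabla u(t)\|_{L^\infty}\to\infty,\qquad\|\theta(t)\|_{B^{\beta-\kappa}_{\infty,\infty}}\to\infty,\qquad\|\theta(t)\|_{\dot H^{\sigma_c}}\to\infty.$$

*Moreover, $f$ is the sum of a function in $\bigcap_mL^\infty(0,T;H^m)$ and a function with values in the span of $\chi_1,\dots,\chi_4$.*

Some $q>1$ is admissible for every $\kappa<\beta-1$, and $q=\infty$ is admissible for $\kappa<(\beta-1)/2$. Solutions of this regularity are unique, by the $L^2$ estimate in [13, §6.3].

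The range of $\kappa$ is sharp, up to its endpoint, for singularities with bounded gradient. The proof of this complementary statement is a standard paraproduct argument.

**Theorem 3.2.** *Let $1<\beta<2$, $\beta-1<\kappa\le2$ and $f\in\bigcap_mL^1(0,T;H^m)$. If a solution $\theta\in\bigcap_mC([0,T);H^m)$ of (1.1) satisfies*

$$\int_0^T\|\nabla\theta\|_\infty^{\kappa/(\kappa+1-\beta)}\,dt<\infty,$$

*then it is bounded in every $H^m$ on $[0,T)$.*

**Remark 3.3.** Theorem 3.1 does not settle the unforced problem, and its force is not smooth in time at $t=T$. It also does not exclude or construct singularities with unbounded gradient in the range $\beta-1\le\kappa<\beta$.

## 4. Commutator estimates

### 4.1. Scales

Choose $\omega\in(\kappa,\gamma)$ with $\alpha<\gamma-\omega$ and $(2-1/q)\omega<\gamma$. Put

$$h=\beta-\omega>1,\qquad d=\frac{\omega}{2\gamma},\qquad d_*=\min\Big\{d,\frac1{4C_*}\Big\},\qquad K_0=\lceil10/d\rceil.$$

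The remaining parameters are chosen in this order:

- a small $\delta>0$;
- an integer $K\ge K_0+10/\delta+2$;
- a large $C_1$;
- a small $c>0$;
- a large starting index $n_0$.

For $n\ge n_0$ set

$$k_n=z^n,\quad l_n=(z-1)z^n,\quad\lambda_n=\rho^n,\quad\varepsilon_n=\lambda_n^{-c},\quad Q_n=\varepsilon_n^{-\delta},$$

$$\mu_n=(Q_n^2\varepsilon_n)^{1/\gamma}\lambda_n,\qquad R_n=\frac{Q_n}{\varepsilon_n\lambda_n},\qquad\sigma=1+h+(1-d)c.$$

Then $2<\sigma<1+\beta$ and $\mu_n\ll\varepsilon_n\lambda_n$. We often omit the index $n$.

Implicit constants are independent of $n$ and $n_0$. In a factor $Q^C$, the exponent depends only on $\beta,h,z$, so $\delta$ can be chosen to make all such factors smaller than $\varepsilon^{-d_*/10}$. We write $A\preceq B$ for $A\lesssim Q_n^CB$, which absorbs powers of $\log\lambda_n$. In a factor $\varepsilon^{-C}$, the exponent is independent of $c$.

Choose integers $N_n\to\infty$ so slowly that $N_n\le(\log\lambda_n)^{1/2}$ and $(\log\lambda_n)^{-1/4}\le\mathsf g_{2N_n}$ for large $n$. Put $T_n=N_n\log Q_n$. Then $e^{-T_n}$ decays faster than every power of $\lambda_n$.

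Divide $[0,T)$ into consecutive intervals $I_{n_0},I_{n_0}',I_{n_0+1},\dots$, with

$$|I_n|=T_n/(\varsigma_0\lambda_n^\omega),\qquad|I_n'|=\varepsilon_n^{C_1}\lambda_n^{-\omega}.$$

*Stage $n$* is $I_n\cup I_n'$. If $t_n$ is the right endpoint of $I_n$, let $\tau=\varsigma_0\lambda_n^\omega(t-t_n)\in[-T_n,0]$ on $I_n$, and let $\tau=0$ on $I_n'$.

At stage $n$ there is one packet for each wave vector $k_j,l_j$ with $n_0\le j\le n$, and one for $k_{n+1}$. The vectors $k_j,l_j$ have *level* $j$, and $k_{n+1}$ has level $n$ during this stage. The three packets of level $n$ are *active*, and the others are *spent*. Put $\mathsf s_k=e^\tau$ for $k\in\{l_n,k_{n+1}\}$, and $\mathsf s_k=1$ otherwise.

### 4.2. A weight

The following weight measures how many packets are needed to generate a given frequency. With $A_n=(\log\lambda_n)^2/\lambda_n$, define at stage $n$

$$\Gamma_t(\xi)=\inf_{m_j\in\mathbb Z}\Big\{A_n\Big|\xi-\sum_{j=n_0}^{n+1}m_jk_j\Big|+\sum_{j=n_0}^{n+1}|m_j|\log Q_j+|m_{n+1}||\tau|\Big\},$$

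$$W=e^{\Gamma_t},\qquad w=\langle\xi\rangle^\sigma W,\qquad\|r\|_*=\|w\hat r\|_2,\qquad J=\min\{1,(T_n-\Gamma_{t_n})_+\}.$$

The function $\Gamma_t$ is even, subadditive and $A_n$-Lipschitz. It is nonincreasing in $t$, also from one stage to the next. Within a stage, $|\partial_t\Gamma_t|\lesssim\lambda^\omega A_n|\xi|$.

**Lemma 4.1.** *At stage $n$:*

1. *If $J(\xi)\ne0$, then $|\xi|\le\lambda\log\lambda$ and $\xi/z^n$ is within $\mathsf g_{2N_n}$ of $\Sigma_{2N_n}$. If $J(\xi)\neq1$, then $W(\xi)\ge e^{T_n-1}$.*
2. *If $k$ has level $j$ and $|\xi-k|\lesssim\lambda_jQ_j^{-2}$, then $J(\xi)=1$ and $\mathsf s_k^{-1}\le W(\xi)\lesssim Q_j^2\mathsf s_k^{-1}$. Also $J=1$ for $|\xi|\le2\mu_{n+1}$.*

*Proof.* Consider a representation of $\xi$ of cost less than $T_n$. Each term $k_j$ with $j\ge n/2$ costs at least $\frac12\log Q_n$, so there are at most $2N_n$ of these. The other terms have total length at most $T_n\lambda^{1/2}$. The remaining error is at most $T_n/A_n\le\lambda(\log\lambda)^{-1/2}$. This gives (1).

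The upper bounds in (2) follow from $l_j=k_{j+1}-k_j$ and $A_n\lambda_jQ_j^{-2}\ll1$. Near $l_n$ or $k_{n+1}$, a representation with $m_{n+1}\ne0$ costs at least $|\tau|$. One with $m_{n+1}=0$ costs at least $T_n\ge|\tau|$, by the preceding count and Corollary 2.2(1). ∎

### 4.3. Estimates in the weighted space

**Lemma 4.2.** *Let $v$ be real with spectrum in $\{|\xi|\le\lambda\log\lambda\}$. Then*

$$|\langle\mathcal B(v,v),v\rangle_*|\preceq\lambda^\omega\varepsilon^{1-d}\|v\|_*^3. \tag{4.1}$$

*If $\phi$ is real with spectrum in $\{\lambda'/4\le|\eta|\le4\lambda'\}$, where $\lambda'\ge1$, and if $0\le2\mu'\le\lambda'$, then, with $S_0=0$,*

$$|\langle\mathcal B(\phi,(1-S_{\mu'})v),v\rangle_*|\preceq\Big(\frac{\lambda'}{\langle\mu'\rangle}\Big)^\sigma\lambda'^{\,\beta}\,\|W\hat\phi\|_1\|v\|_*^2. \tag{4.2}$$

*Proof.* Let $\eta,\xi$ be the input frequencies and $\zeta=\xi+\eta$. On the region $4|\eta|\le\min(|\xi|,|\zeta|)$, symmetrize under $(\eta,\xi)\mapsto(-\eta,\zeta)$. Up to a factor $1/2$, the kernel becomes

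$$(\eta\wedge\xi)\Big[(|\xi|^{-s}-|\eta|^{-s})\big(w(\zeta)^2-w(\xi)^2\big)+(|\xi|^{-s}-|\zeta|^{-s})w(\xi)^2\Big].$$

We have $|\Gamma_t(\zeta)-\Gamma_t(\xi)|\le\min\{\Gamma_t(\eta),A_n|\eta|\}$. Hence the kernel is bounded by

$$C(1+A_n|\xi|)\,|\eta|^\beta W(\eta)\,w(\xi)w(\zeta),$$

and $A_n|\xi|\le(\log\lambda)^3$.

Outside this region, $|\xi|,|\zeta|\le5|\eta|$ and $|b|\lesssim|\eta|^\beta$. For (4.2) we use $w(\zeta)\lesssim(\lambda'/\langle\mu'\rangle)^\sigma W(\eta)w(\xi)$ there.

For (4.1) we first remove the region above and its image under $\xi\leftrightarrow\eta$. On what remains, $|\xi|\approx|\eta|$ and $w(\zeta)\lesssim W(\eta)w(\xi)$. Young's inequality finishes the proof, since

$$\|W|\eta|^\beta\hat v\|_1\lesssim(\lambda\log\lambda)^{1+\beta-\sigma}\|v\|_*,\qquad\lambda^{1+\beta-\sigma}=\lambda^\omega\varepsilon^{1-d}.\qquad∎$$

**Lemma 4.3.** *Let $\mathfrak n=w(1-S_{\mu_n})J^2$. If $\phi$ has spectrum in $\{|\eta|\le\mu_n/4\}$, then*

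$$\big\|\langle\lambda x\rangle^{-1}\mathfrak n\big(\mathcal B(\phi,\psi)-\mathcal A_\phi\psi\big)\big\|_2\lesssim\varepsilon^{-C}\,\||\eta|^\beta\hat\phi\|_1\|\psi\|_*.$$

*Proof.* For $|\eta|\le\mu_n/4$ we have $|\mathfrak n(\xi+\eta)-\mathfrak n(\xi)|\lesssim|\eta|\mu_n^{-1}w(\xi)$. This difference vanishes unless $\mu_n/2\le|\xi|\le2\lambda\log\lambda$, and then $|b|\lesssim|\xi||\eta|^\gamma$. So the commutator $[\mathfrak n,\mathcal B(\phi,\cdot)]\psi$ obeys the stated bound in unweighted $L^2$. The multiplier $\mathcal A_\phi$ commutes with $\mathfrak n$. It remains to apply (2.2) to $\mathfrak n\psi$. ∎

## 5. A controlled system of wave packets

### 5.1. The control

Let $D_n=D(k_n,l_n)$ and $\varpi_n=Q_n\varepsilon_n(\log\lambda_n)^{1/2}\lambda_n^\gamma$, and put

$$g_n^0(D)=g^0(D/\varpi_n),\qquad g_n^1(D)=\varsigma\sum_\pm g^1\big((D\pm D_n)/\varpi_n\big).$$

Define $a_{n_0}=0$ and $a_{n+1}-a_n=Q_n\varepsilon_n^{-1}\lambda_n^{-1-\gamma}z^n$.

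**Lemma 5.1.** *There is a smooth path $a:[0,T)\to\mathbb R^2$, constant near the endpoints of all the intervals, with the following properties.*

1. *On $I_n$, the function $\tilde a=a-a_n$ vanishes at the endpoints and satisfies $|\tilde a|\le\varepsilon^{-1}\lambda^{-\gamma}$. It is periodic with period at most $\varepsilon^{C_1}\lambda^{-\omega}$. For $|D|\lesssim\lambda^\gamma$, the mean of $e^{i\tilde a\cdot D}$ over a period is $g_n^0(D)+g_n^1(D)+O(\varepsilon^{C_1})$.*
2. *On $I_n'$, the path moves along the segment from $a_n$ to $a_{n+1}$.*
3. *At stage $n$, $|\dot a|+\lambda^{-\omega}|\ddot a|\lesssim\lambda^{\omega-\gamma}\varepsilon^{-C}$.*

*Proof.* By (2.5), $g_n^0+g_n^1$ is the characteristic function of a probability density. Its mass outside $\{|a|\le\frac12\varepsilon^{-1}\lambda^{-\gamma}\}$ is smaller than every power of $Q^{-1}$. Divide this disc into $O(\varepsilon^{-C})$ cells of diameter $\varepsilon^{C_1}\lambda^{-\gamma}$.

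In each period, let $\tilde a$ rest at a point of each cell for a time proportional to its mass. Reserve a fraction $\varepsilon^{C_1}$ of the period for smooth transitions, starting and ending at $0$. Choose the period to divide $|I_n|$ and to be comparable to $\varepsilon^{C_1}\lambda^{-\omega}$. On $I_n'$ use a smooth step. ∎

Taking $c$ small makes $\dot a$ bounded. The packets will travel with their group velocities. Accordingly, for $k$ of level $j$, put

$$x_n=-\sum_{i\ge n}\nabla\Omega(k_{i+1})(a_{i+1}-a_i),\qquad X_k(t)=x_j+\nabla\Omega(k)\big(a(t)-a_j\big).$$

Always $|X_k(t)|\lesssim R_j$.

**Lemma 5.2.** *For all small $c$ outside a countable set, the following holds on $I_n$. If $k$ has level $j$, then $|X_k|\approx R_j$. If $k'\neq k$ has level at least $j$ and the two packets are not both active, then $|X_k-X_{k'}|\gtrsim R_j$.*

*Proof.* The oscillation $\tilde a$ moves $X_k$ by $O(R_j/Q_j)$, so we may set $a=a_n$. After rotation and division by $R_j$, both $X_k$ and $X_k-X_{k'}$ are power series in $\rho^{c(1+\delta)}$. Their coefficients depend only on the types of the packets and on differences of indices.

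The constant term is either $-\nabla\Omega(z)1$ or a difference of two of the matrices $\nabla\Omega(1),\nabla\Omega(z-1),\nabla\Omega(z)$ applied to $1$. It is therefore nonzero. The same holds for the limiting series obtained as $n\to\infty$.

We exclude the countably many $c$ at which one of these series vanishes. Convergence as $n\to\infty$ then gives uniform lower bounds for $|X_k|$, and for $|X_k-X_{k'}|$ when the difference of levels is bounded. For large differences of levels, use $|X_{k'}|\ll|X_k|$. ∎

### 5.2. The system

The unknowns are complex packets $M_k$ and a real remainder $r$, with $r(0)=0$. Write

$$\mathcal M=\sum_k(M_k+\overline{M_k}),\qquad v=Jr,\qquad\tilde\theta=\Theta+\mathcal M+v.$$

Here $\Theta(t)\in\operatorname{span}(\chi_i)$ is determined by

$$\ell(\Theta+\mathcal M+S^tr)=(0,\dot a^\perp). \tag{5.1}$$

The multiplier $S^t$ equals $S_{\mu_n}$ on $I_n$, and interpolates linearly in time between $S_{\mu_n}$ and $S_{\mu_{n+1}}$ on $I_n'$.

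The remainder solves

$$\partial_tr+\dot a\cdot\mathcal Rr+\nu\Lambda^\kappa r=-J\mathcal N, \tag{5.2}$$

$$\mathcal N=\partial_t\mathcal M+\nu\Lambda^\kappa\mathcal M+\tfrac12\mathcal B(\tilde\theta,\tilde\theta)-\dot a\cdot\mathcal Rv.$$

On $I_n'$ all packets evolve freely, that is, $(\partial_t+\dot a\cdot\mathcal R)M_k=0$. To define their evolution on $I_n$, set, for $k$ of level $j$,

$$\mu_k=\min\{\mu_n,\lambda_jQ_j^{-2}\},\qquad\mathcal D_k=\mathcal B(S_{\mu_k}r,\cdot)-\mathcal A_{S^tr}.$$

The *envelope* of a function $M$ of level $j$ about a point $X$ is the function $A$ defined by

$$M(x)=\lambda_j^{-h}e^{ik\cdot(x-X)}A(y),\qquad y=\varepsilon_j\lambda_j(x-X).$$

The frequency dual to $y$ is denoted by $\zeta$ and is called the *offset*.

**Spent packets.** Let $M_k=\sum_{i=0}^{K_0}M_k^{(i)}$, where $M_k^{(i)}(t_j)=0$ for $i\ge1$. The term $M_k^{(0)}$ evolves freely. The other terms evolve freely on each $I_n'$, while on $I_n$

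$$(\partial_t+\dot a\cdot\mathcal R)M_k^{(i)}=-\mathcal D_kM_k^{(i-1)}. \tag{5.3}$$

**Active packets.** Put $V_k=E_{-\tilde a}M_k$, let $\mathcal V$ be the sum of the three $V_k$ and their conjugates, and let $Z=Q\log(1/\varepsilon)$. We need the following objects.

- $\tilde r$ is the part of $E_{-\tilde a}r$ with offset at most $Z/2$ from one of $\pm k_n,\pm l_n,\pm k_{n+1}$.
- $\mathcal P_k$ is a smooth cutoff about $k$, equal to $1$ for offsets at most $5Z$ and to $0$ for offsets at least $10Z$.
- $\mathcal B_1$ is the bilinear operator with symbol $b\,g_n^1(D)$.
- $\chi_*$ is a fixed Schwartz function with compact spectrum and $\chi_*(y)=1+O(|y|^K)$.

With $y=\varepsilon\lambda(x-x_n)$, the active packets solve

$$\partial_tV_k=-\mathcal P_k\Big[\mathcal G+E_{-\tilde a}\big(\chi_*(y/Q)\,\mathcal D_kM_k\big)\Big], \tag{5.4}$$

$$\mathcal G=\tfrac12\mathcal B_1(\mathcal V,\mathcal V)+\mathcal B_1(\tilde r,\mathcal V).$$

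Denote the envelopes of $V_{k_n},V_{l_n},V_{k_{n+1}}$ about $x_n$ by $P,e_LL,e_HH$, and put $U=(P,L,H)$. A constant phase inherited from the preceding stage multiplies both $P$ and $H$. We suppress it, since (2.3) is invariant under this operation.

**Seeds.** It remains to prescribe $L$ and $H$ at the beginning of $I_n$. Fix a smooth radial $\chi$ with $0\le\chi\le1$, supported in the unit disc and equal to $1$ for $|y|\le\rho^{-1/2}$. With $\rho_1=\rho^{1-c}$, define

$$\sin\vartheta_0(y)=\frac{\rho^{-h}}{e_H}\,\chi(\rho_1y),\qquad\tan\frac\vartheta2=e^\tau\tan\frac{\vartheta_0}2,\qquad\mathbf U=(\cos\vartheta,\sin\vartheta,\sin\vartheta).$$

Since $e_H>\rho^{-h}$, the function $\vartheta_0$ is smooth with values in $[0,\pi/2)$. Also $\chi=1$ on its support, and $\partial_\tau\vartheta=\sin\vartheta$. Hence $U^0=\mathbf U+(\chi-1,0,0)$ solves (2.3) for each $y$.

For a smooth compactly supported $F$, write $F^\flat=S_{\sqrt Q}F$. At the beginning of $I_n$ write

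$$P=\chi^\flat+\pi,$$

with $\pi=0$ when $n=n_0$. Let $\pi'=S_{c_1Q\sqrt{\log\lambda}}\,\pi$, where $c_1$ is a small constant, and put

$$U^1=(\pi',0,0)+F_1\operatorname{Re}\pi'+F_2\operatorname{Im}\pi',$$

$$F_1=\mathbf U-(1,0,0)+(\tau-\sec\vartheta_0)\,\partial_\tau\mathbf U,\qquad F_2=i(\cos\vartheta-1,-\sin\vartheta,0).$$

The scaling, time translation and phase symmetries of (2.3) show that $U^1$ solves the linearization of (2.3) about $U^0$. Its third component vanishes at $\tau=0$. Thus $U^1$ prevents the error $\pi'$ from passing to the next packet.

Define $U^{\rm app}$ by replacing $U^0,F_1,F_2$ in $U^0+U^1$ with $U^{0\flat},F_1^\flat,F_2^\flat$. The initial values of $L$ and $H$ are those of $U^{\rm app}$ at $\tau=-T_n$.

### 5.3. A priori estimates

On each interval the system is an ordinary differential equation, with bounded operators, for functions with bounded spectra. It can therefore be continued as long as the following estimates hold. Put $K'=K-K_0$.

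**Proposition 5.3.** *For $n_0$ large, the system has a solution on $[0,T)$ with $\|r\|_*\le1$. A packet of level $j$ has spectrum in $\{|\xi-k|\lesssim\lambda_jQ_j^{-2}\}$, and its envelope about $X_k(t)$ satisfies*

$$\|\langle y\rangle^{K'}A_k\|_{H^2}\lesssim\mathsf s_k. \tag{5.5}$$

*At stage $n$ we also have $\|M_{k_n}\|_\infty\gtrsim\lambda_n^{-h}$.*

We prove the packet estimates assuming $\|r\|_*\le1$, and then improve this assumption.

#### Step 1: Advection by the remainder

Let $\mu'=\mu_k$. Since $\|r\|_{H^\sigma}\lesssim1$, the Cauchy–Schwarz inequality gives

$$\|\widehat{\nabla u[S_{\mu'}r]}\|_1+\|\nabla^2u[S_{\mu'}r]\|_2+\mu'\,\big|u[(S^t-S_{\mu'})r](0)\big|\lesssim\mu_n^{1+\beta-\sigma}\preceq\lambda_n^\omega\varepsilon_n^{1+d}. \tag{5.6}$$

The same bound holds with $u[\cdot]$ replaced by $\mu'^{-s}\nabla$. On $I_n$, the last term on the left occurs only when $\mu'=\lambda_jQ_j^{-2}$.

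On envelopes, $\nabla$ and $u[\cdot]$ act as smooth multipliers of sizes $\lambda_j$ and $\lambda_j^\gamma$. Also $\lambda_j|x|\lesssim Q_j\varepsilon_j^{-1}\langle y\rangle$. It follows that on $I_n$, for $1\le m\le K$,

$$\|\langle y\rangle^{m-1}\mathcal D_kA\|_{H^2}\preceq\lambda_n^\omega\varepsilon_n^{1+d}\,\varepsilon_j^{-1}\,\|\langle y\rangle^mA\|_{H^2}. \tag{5.7}$$

When two derivatives fall on a coefficient, we use its $L^2$ bound together with $H^2\subset L^\infty$.

#### Step 2: The active packets

We work in the norm

$$\|A\|_Y^2=\sum_{|\mathbf m|\le K}\big\|e^{|\zeta|/Q}\partial_\zeta^{\mathbf m}\hat A\big\|_2^2.$$

Let $Y^+$ be the same norm with weight $e^{\rho_1|\zeta|/Q}$. We show by induction on $n$ that

$$\|\pi\|_{Y^+}\le\varepsilon_n^{d/2}. \tag{5.8}$$

By Corollary 2.2, only main triads contribute to $\mathcal G$. In envelope variables, $\frac12\mathcal B_1(\mathcal V,\mathcal V)$ therefore gives the right side of (2.3), with each product replaced by a bilinear multiplier $\mathfrak m$. For offsets $O(Z)$ these multipliers satisfy

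$$|\mathfrak m|\le1+O(\varepsilon Z),\qquad|\partial^{\mathbf m}\mathfrak m|\lesssim Q^{-|\mathbf m|}.$$

On the spectrum of $U^{\rm app}$, where the cutoff $g^1$ equals $1$, the difference $\mathfrak m-1$ and its derivatives are $O(\varepsilon Z)$. Young's inequality gives

$$\|\mathfrak m(A,A')\|_Y\lesssim\|A\|_Y\|e^{|\zeta|/Q}\hat A'\|_1\preceq\|A\|_Y\|A'\|_Y. \tag{5.9}$$

We need a sharper bound when one factor is $P^{0\flat}$, the first component of $U^{0\flat}$. This function is bounded in the Schwartz class. Setting its offset to zero in $\mathfrak m$ therefore costs $O(Q^{-1})$, and so does commuting with the weight or with $\partial_\zeta^{\mathbf m}$. Since $0\le P^0\le1$,

$$\|\mathcal P_k\,\mathfrak m(P^{0\flat},A)\|_Y\le(1+O(Q^{-1}))\|A\|_Y. \tag{5.10}$$

Put $(\mathsf e_P,\mathsf e_L,\mathsf e_H)=U-U^{\rm app}$, and let

$$\mathsf x=\|\mathsf e_P\|_Y,\qquad\mathsf y=e^{-\tau}\big(\|\mathsf e_L\|_Y+\|\mathsf e_H\|_Y\big).$$

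Assume for the moment that $\mathsf x+\mathsf y\le\varepsilon^{d/2}$. Apart from the linearization about $U^{0\flat}$, the equation for the error contains four kinds of terms. After dividing the $L$ and $H$ components by $e^\tau$, they have the following sizes in $Y$.

- The errors due to $\mathfrak m\ne1$ and to the cutoffs $\flat$ are $\preceq\varepsilon$.
- The terms quadratic in $U^1$ and the error are $\preceq\varepsilon^d$, by (5.9).
- The term containing $\mathcal D_k$ is $\preceq\varepsilon^d$. By (5.6), its coefficients multiplied by $\chi_*(y/Q)$ have Fourier transforms that are $\preceq\varepsilon^d$ in $L^1$ and supported in $|\zeta|\lesssim1$. The operators $E_{\pm\tilde a}$ are bounded on $Y$.
- The term containing $\tilde r$ is $\preceq\varepsilon^{2-d}\varepsilon^{-1/2}$. By Lemma 4.1(2), the envelope of $\tilde r$ near $k$ has $L^2$ norm $\lesssim\mathsf s_k\varepsilon^{2-d}$. Its offsets are at most $Z/2$, so (5.9) applies.

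Consequently, for some $F\preceq\varepsilon^d$,

$$\mathsf x'\le Ce^{2\tau}\mathsf y+F,\qquad\mathsf y'\le CQ^{-1}\mathsf y+C\mathsf x+F.$$

In the second inequality, (5.10) cancels the derivative of $e^{-\tau}$.

Initially $\mathsf y=0$. Also $\mathsf e_P=\pi-\pi'$ up to a term of size $O(T_ne^{-2T_n})$. Hence (5.8) gives initially

$$\mathsf x\lesssim e^{-c_2\sqrt{\log\lambda}}\varepsilon^{d/2}$$

for some $c_2>0$. Apply Gronwall's inequality to $\mathsf y+C(1+|\tau|)\mathsf x$. The coefficient $Q^{-1}+(1+|\tau|)e^{2\tau}$ has bounded integral on $[-T_n,0]$, so

$$\mathsf x+\mathsf y\lesssim T_n^2\big(e^{-c_2\sqrt{\log\lambda}}\varepsilon^{d/2}+F\big)=o(\varepsilon^{d/2}). \tag{5.11}$$

This closes the temporary assumption, and it shows that $\|U_k\|_Y\lesssim\mathsf s_k$ for each component.

At $\tau=0$ we obtain

$$e_HH=\rho^{-h}\big(\chi(\rho_1\cdot)\big)^\flat+e_H\mathsf e_H.$$

Consider free evolution of a packet of level $j$, with envelope taken about $X_k(t)$. Up to a constant phase it is a multiplier $e^{-i\Phi(\zeta)}$, where $\Phi$ vanishes to second order at $0$ and

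$$|\partial^{\mathbf m}\Phi|\lesssim Q_j\varepsilon_j\qquad(|\mathbf m|\ge2). \tag{5.12}$$

This follows from $|a(t)-a_j|\lesssim Q_j\varepsilon_j^{-1}\lambda_j^{-\gamma}$. Thus the evolution on $I_n'$ is bounded on $Y$ and changes the leading profile by $\preceq\varepsilon$. It moves the packet $k_{n+1}$ to $x_{n+1}$.

Passing to level $n+1$ replaces $y$ by $\rho_1y$ and multiplies the envelope by $\rho^h$. The norm $Y$ at level $n$ then controls the norm $Y^+$ at level $n+1$. So (5.11) gives (5.8) at the next stage.

Finally, $\|A\|_Y$ controls $\|\langle y\rangle^KA\|_{H^2}$ up to a factor $Q^2$. Applying this to the small terms proves (5.5) for the active packets, with $K$ in place of $K'$. Since $\|P\|_2\gtrsim1$, the weighted bound also gives $\|M_{k_n}\|_\infty\gtrsim\lambda^{-h}$.

#### Step 3: The spent packets

Each iteration in (5.3) enlarges the spectrum by at most $2\lambda_jQ_j^{-2}$. The offsets are therefore $\lesssim\varepsilon_j^{-1}Q_j^{-2}$. By (5.12), free evolution is uniformly bounded on the weighted $H^2$ spaces of such envelopes.

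Duhamel's formula and (5.7), summed over $n>j$, give

$$\|\langle y\rangle^{K-i}A_k^{(i)}\|_{H^2}\lesssim\varepsilon_j^{id/2},\qquad0\le i\le K_0. \tag{5.13}$$

This completes the proof of (5.5).

We record two consequences. A function of level $j$ with spectrum as in Proposition 5.3 and envelope $A$ has

$$\|\cdot\|_*\lesssim Q_j^2\varepsilon_j^{d-2}\mathsf s_k^{-1}\|A\|_2. \tag{5.14}$$

Also $\|W\hat M_k\|_1\lesssim Q_j^2\lambda_j^{-h}$, and

$$\int_{\mu'\le|\xi|\le2\mu'}\big(|\hat{\mathcal M}|+|\hat r|\big)\,d\xi\lesssim\mu'^{-h}\qquad(\mu'\ge1). \tag{5.15}$$

Since $h>1$, the function $\Theta$ defined by (5.1) is uniformly bounded.

#### Step 4: The remainder, nonoscillatory terms

The weight is nonincreasing in time, so (5.2) gives

$$\frac12\frac d{dt}\|r\|_*^2\le-\langle\mathcal N,v\rangle_*.$$

By (5.1), $\mathcal N=\mathcal N_1+\dots+\mathcal N_5$, where

$$
\begin{aligned}
\mathcal N_1&=\tfrac12\mathcal B(\Theta,\Theta)+\mathcal B(\Theta,v)+\tfrac12\mathcal B(v,v)-\dot a\cdot\mathcal Rv,\\
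\mathcal N_2&=\nu\Lambda^\kappa\mathcal M+\mathcal B(\Theta,\mathcal M)-\mathcal A_\Theta\mathcal M,\\
\mathcal N_3&=\tfrac12\mathcal B(\mathcal M,\mathcal M)-\mathcal A_{\mathcal M}\mathcal M,\\
\mathcal N_4&=\sum_k\mathcal B\big((1-S_{\mu_k})v,M_k\big)+\text{c.c.},\\
\mathcal N_5&=\sum_k(\partial_t+\dot a\cdot\mathcal R+\mathcal D_k)M_k+\text{c.c.}
\end{aligned}
$$

We first work on $I_n$. Call a term *negligible* if its contribution to $\langle\mathcal N,v\rangle_*$ is $\preceq\lambda^\omega\varepsilon^{d_*}$. There are $O(\log\lambda)$ packets, so summing over packets or pairs of packets does not affect this property.

**The terms $\mathcal N_1$ and $\mathcal N_2$.** The first is negligible by Lemma 4.2 and the skew-adjointness of $\dot a\cdot\mathcal R$. By (2.2) and (5.14), $\|\mathcal N_2\|_*\lesssim(1+\lambda^\kappa)\varepsilon^{-C}$. This is negligible because $\kappa<\omega$ and $c$ is small.

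**Self-interactions in $\mathcal N_3$.** For $\xi$ near $k$ and $\eta$ near $\pm k$, both factors of $b$ vanish to first order:

$$|b(\xi,\eta)|\lesssim\lambda_j^{-s}\big(|\xi-k|+|\eta\mp k|\big)^2.$$

By (5.5) and the submultiplicativity of $W$, the terms $\mathcal B(M_k,M_k)$ and $\mathcal B(M_k,\overline{M_k})$ have norm $\lesssim Q_j^C\lambda_j^\omega\varepsilon_j^d$. They are negligible.

**Distinct packets in $\mathcal N_3$.** Let $M,M'$ be packets, or their conjugates, of levels $i\le j$. By Lemma 5.2 and (5.5), their values at the origin carry extra factors $Q_i^{-K'}$ and $Q_j^{-K'}$. Thus $\mathcal A_{M'}M$ is negligible, and so is $\mathcal A_MM'$ when $j-i$ is bounded. If $j-i$ is bounded and the packets are distinct and not both active, then $\mathcal B(M,M')$ gains the same factor from their separation.

If $j-i$ is large, let $X$ be the center of $M$. On the disc $|x|\le|X|/2$, apply (2.2) with suprema over this disc. They gain $Q_i^{-K'}$. Outside the disc, apply (2.2) globally and use the decay of $M'$. The envelope of $\mathcal B(M,M')-\mathcal A_MM'$, at level $j$, then has $L^2$ norm

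$$\lesssim\lambda_i^\omega Q_i^{1-K'}Q_j\varepsilon_j^{-1}\lesssim\lambda_j^\omega\varepsilon_j^8.$$

Here we used $Q_i^{1-K'}\le\varepsilon_i^{10}$ and $10c<\omega$. In all these estimates the factors $\mathsf s_k$ from (5.5) cancel the factors $\mathsf s_k^{-1}$ from the weight. The only terms of $\mathcal N_3$ that remain are the products $\mathcal B(M,M')$ of distinct active packets.

**The term $\mathcal N_4$.** If $\lambda_jQ_j^{-2}\le\mu_n$, then (4.2) bounds the contribution of the packet by

$$Q_j^C\lambda_j^\omega\preceq\mu_n^\omega\preceq\lambda^\omega\varepsilon^{2d}.$$

Call the other packets *recent*. For them $\mu_k=\mu_n$. The part paired with $S_{\mu_n}v$ has input frequencies comparable to $\lambda_j$, and $|b|\lesssim\mu_n^\beta$ by (2.1). It contributes $\preceq\mu_n^\beta\lambda_j^{-h}\le\mu_n^\omega$. What remains is

$$\big\langle\mathcal B(v^\sharp,M_k),v^\sharp\big\rangle_*,\qquad v^\sharp=(1-S_{\mu_n})v,\quad k\text{ recent}. \tag{5.16}$$

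**The term $\mathcal N_5$.** A spent packet contributes $\mathcal D_kM_k^{(K_0)}$, which is negligible by (5.7), (5.13) and (5.14). For the active packets, removing $\chi_*(y/Q)$ from (5.4) costs a factor $Q^{1-K'}\le\varepsilon^{10}$. Removing the cutoffs $\mathcal P_k$ costs a factor $e^{-5Z/Q}=\varepsilon^5$, by the bounds in $Y$. Hence, up to negligible terms,

$$\mathcal N_5=-E_{\tilde a}\mathcal G. \tag{5.17}$$

#### Step 5: Averaging

We claim that, in (5.16) and in the products of distinct active packets, the phase $e^{i\tilde a\cdot D}$ may be replaced by $g_n^0(D)+g_n^1(D)$ after integration in time. Put $\varrho=wE_{-\tilde a}v^\sharp$, so that $\|\varrho\|_2\lesssim1$. We first show that

$$\|\langle\lambda x\rangle^{-1}\partial_t\varrho\|_2\lesssim\lambda^\omega\varepsilon^{-C}, \tag{5.18}$$

with $C$ independent of $C_1$.

The terms coming from $\partial_tw$ and from dissipation obey this bound. A multiplier with bounded Lipschitz symbol is bounded on $L^2$ with weight $\langle\lambda x\rangle^{\pm1}$. For $E_{-\tilde a}$, restricted to frequencies at least $\mu_n$, the norm is $\lesssim\varepsilon^{-C}$. It therefore suffices to estimate $\langle\lambda x\rangle^{-1}\mathfrak n\mathcal N$, with $\mathfrak n$ as in Lemma 4.3.

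Split $\tilde\theta=\phi+\psi$, where $\phi=S_{\mu_n/8}\tilde\theta$. Then

$$\mathfrak n\mathcal N=\mathfrak n\Big[(\partial_t+\dot a\cdot\mathcal R+\nu\Lambda^\kappa)\mathcal M+\tfrac12\mathcal B(\psi,\psi)+\big(\mathcal B(\phi,\psi)-\mathcal A_\phi\psi\big)+(\mathcal A_\phi-\dot a\cdot\mathcal R)\psi\Big].$$

We have $\|\psi\|_*\lesssim\varepsilon^{-C}$ and $\||\eta|^\beta\hat\phi\|_1\lesssim\lambda^\omega$. The first term is controlled by (5.3) and (5.4). The second is controlled by Young's inequality, since $\psi$ has frequencies between $\mu_n/8$ and $\lambda\log\lambda$. Lemma 4.3 controls the third.

By (5.1), the last term is $\mathcal A_{\phi'}\psi$ with $\phi'=\phi-\Theta-\mathcal M-S^tr$. This function has frequencies at least $\mu_n/8$, so (5.15) controls the last term. This proves (5.18).

Now (5.16) equals $\langle\mathcal T(t,\tilde a(t))\varrho,\varrho\rangle$. The operator $\mathcal T(t,\mathsf a)$ has Fourier kernel

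$$\frac{w(\xi')}{w(\xi)}\;b(\xi,\xi'-\xi)\;e^{i\mathsf a\cdot D(\xi,\xi'-\xi)}\;\widehat{E_{-\tilde a}M_k}(\xi'-\xi),$$

smoothly restricted to $\mu_n/2\le|\xi|,|\xi'|\le2\lambda\log\lambda$. A recent packet is centered within distance $\varepsilon^{-C}/\lambda$ of the origin. Apply Schur's test to this kernel and to its first derivatives in $\xi$, $\xi'$ and $t$. For $|\mathsf a|\le\varepsilon^{-1}\lambda^{-\gamma}$ we find

$$\|\langle\lambda x\rangle\mathcal T\|+\|\langle\lambda x\rangle\mathcal T^*\|+\lambda^{-\omega}\|\partial_t\mathcal T\|\lesssim\lambda^\omega\varepsilon^{-C},$$

where the norms are operator norms on $L^2$. With (5.18), this gives

$$\Big|\frac d{dt}\big\langle\mathcal T(t,\mathsf a)\varrho,\varrho\big\rangle\Big|\lesssim\lambda^{2\omega}\varepsilon^{-C_0}$$

for fixed $\mathsf a$, where $C_0$ is independent of $C_1$. The products of active packets are linear in $\varrho$ and satisfy the same bound.

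Freeze $t$ on each period and use Lemma 5.1(1). On any initial subinterval of $I_n$, the replacement costs $O(T_n\varepsilon^{C_1-C_0})$. This proves the claim for large $C_1$.

It remains to estimate the averaged terms.

*The part containing $g_n^0$.* Here $|D|\lesssim\varpi_n\ll\mu_n^\gamma$. No product of distinct active packets has such a small detuning, because $b$ does not vanish at their wave vectors. In (5.16) all three legs have length at least $\mu_n$. By the lower bound following (2.1), they are all comparable to $\lambda_j$. Thus $|b|\lesssim\lambda_j\mu_n^\gamma$, and the contribution is

$$\preceq\lambda_j^{1-h}\mu_n^\gamma\le\mu_n^\omega,$$

which is negligible.

*The part containing $g_n^1$.* By Lemma 4.1(1) and Corollary 2.2(2), only triads close to $z^n$ times a main triad occur. In particular the packet in (5.16) is active. The products of active packets, together with the part of (5.16) in which the input $v^\sharp$ has offset at most $Z/2$, add up to $E_{\tilde a}\mathcal G$. This cancels (5.17).

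If the input $v^\sharp$ has offset greater than $Z/2$, then (2.4) forces the packet to have offset at least $Z/(4C_*)$. Its bound in $Y$ supplies the factor $e^{-Z/(4C_*Q)}=\varepsilon^{1/(4C_*)}$. This part is negligible too.

#### Step 6: Conclusion

Steps 4 and 5 show that $\|r\|_*^2$ increases by at most $C\varepsilon_n^{d_*/2}$ on any initial subinterval of $I_n$.

On $I_n'$ neither separation nor averaging is needed. Use Lemma 4.2 for $\mathcal N_1$ and $\mathcal N_4$. Use (2.2), (5.6) and $|X_k|\lesssim R_j$ for the other terms. This gives

$$|\langle\mathcal N,v\rangle_*|\lesssim\lambda^\omega\varepsilon^{-C_0},$$

after enlarging $C_0$ independently of $C_1$. The increase on $I_n'$ is therefore $O(\varepsilon^{C_1-C_0})$.

Fix $C_1=C_0+2$. Summing over the stages gives

$$\|r\|_*^2\lesssim\sum_{n\ge n_0}\varepsilon_n^{d_*/2},$$

which is less than $1/2$ for $n_0$ large. A continuity argument completes the proof of Proposition 5.3. ∎

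## 6. Blow-up for $0<\kappa<\beta-1$: Proof of Theorem 3.1

Set $\theta=\Theta+\mathcal M+r$. By (5.2), it solves (1.1) in the interior of each interval with $f=\partial_t\Theta+\nu\Lambda^\kappa\Theta+f_1$, where

$$f_1=(1-J)\mathcal N-\dot a\cdot\mathcal R(1-J)r+\tfrac12\big[\mathcal B(\theta,\theta)-\mathcal B(\tilde\theta,\tilde\theta)\big].$$

### 6.1. The high-frequency part of the force

At stage $n$ all spectra lie in $\{|\xi|\le\lambda_n^2\}$, and $\|\mathcal N\|_*$ is bounded by a fixed power of $\lambda_n$. We also have $\theta-\tilde\theta=(1-J)r$. Lemma 4.1(1) therefore gives

$$\|f_1\|_{H^m}\lesssim_m\lambda_n^{C_m}e^{-T_n}\qquad\text{for every }m. \tag{6.1}$$

The right side is bounded in $n$.

At the beginning of $I_n$, for $n>n_0$, the seeds make $\mathcal M$ and $\Theta$ jump. The total jump $\mathcal J_n$ also satisfies (6.1). On $I_{n-1}'$, add $\varphi_n(t)\mathcal J_n$ to $\theta$, where $\varphi_n$ increases linearly from $0$ to $1$. This makes $\theta$ continuous in every $H^m$ and changes the force by another term satisfying (6.1). These corrections do not affect any estimate below.

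### 6.2. The low-frequency part of the force

Since $\Theta$ is bounded, it remains to estimate $\partial_t\Theta$. We claim that at stage $n$

$$\|\partial_t\Theta\|_{H^m}\lesssim_m1+\lambda_n^{2\omega-\gamma}\varepsilon_n^{-C}. \tag{6.2}$$

Write (5.1) as

$$\ell(\Theta)=(0,\dot a^\perp)-\ell\big((1-S^t)\mathcal M\big)-\ell\big(S^t(\mathcal M+r)\big).$$

The derivative of the first term obeys (6.2), by Lemma 5.1. The second term, and the terms containing $\partial_tS^t$, involve only frequencies between $\mu_n$ and $C\lambda_n$. Such frequencies contribute $\lesssim\lambda^{1-h}\varepsilon^{-C}$ to $\ell$, and these terms vary at a rate $\lesssim\lambda^\omega\varepsilon^{-C}$. Since $1-h=\omega-\gamma$, they also obey (6.2).

Because $J=1$ on the support of $S^t$,

$$S^t\partial_t(\mathcal M+r)=-S^t\Big[\tfrac12\mathcal B(\tilde\theta,\tilde\theta)+\nu\Lambda^\kappa(\mathcal M+r)\Big].$$

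Let $\varphi(\xi)$ be the symbol of the functional $\ell\circ S^t$. It satisfies $|\varphi|\lesssim\langle\xi\rangle$, and $|\nabla\varphi|\lesssim1$ for $|\xi|\ge1$. Bounded input frequencies contribute $O(1)$.

By (5.15), the dissipation at frequency $\mu'\ge1$ contributes $O(\mu'^{1+\kappa-h})$. Two inputs of comparable size $\mu'$ contribute $O(\mu'^{1+\beta-2h})$. Both quantities are $O(\mu'^{2\omega-\gamma})$.

For inputs with $|\eta|\le|\xi|/4$ and $|\xi|\approx\mu'\ge8$, replace $\varphi(\xi+\eta)$ by $\varphi(\xi)$. The error is again $O(\mu'^{2\omega-\gamma})$. For $\xi$ in the support of $\varphi$, (5.1) and (5.15) give

$$\int_{|\eta|\le|\xi|/4}b(\eta,\xi)\,\hat{\tilde\theta}(\eta)\,d\eta=i\dot a\cdot\Omega(\xi)+O(|\xi|^\omega).$$

So these inputs contribute $O(\mu'^{2\omega-\gamma}+|\dot a|\mu'^\omega)$. Summing over dyadic $\mu'\le\lambda\log\lambda$ proves (6.2).

Stage $n$ lasts $O(T_n\lambda_n^{-\omega})$. Since $(2-1/q)\omega<\gamma$ and $c$ is small, (6.1) and (6.2) give $f\in L^q(0,T;H^m)$ for every $m$. All parts of $f$ other than $\partial_t\Theta$ are bounded in time.

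### 6.3. The singularity

The initial value is a Schwartz function, since $r(0)=0$ and $\pi=0$ at the first stage. By (5.15), $\theta$ is bounded in $B^h_{\infty,\infty}$. As $h>1+\alpha$, it is bounded in $C^{1,\alpha}$.

At stage $n$, apply to $\theta$ a smooth Fourier cutoff to the disc of radius $\epsilon_0\lambda_n$ about $k_n$. The result is $M_{k_n}$ plus an error of size $O(\lambda_n^{1-\sigma})=o(\lambda_n^{-h})$ in $L^\infty$. Proposition 5.3 and Bernstein's inequality give

$$\|\nabla u(t)\|_\infty\gtrsim\lambda_n^\omega,\qquad\|\theta(t)\|_{B^{\beta-\kappa}_{\infty,\infty}}\gtrsim\lambda_n^{\omega-\kappa},\qquad\|\theta(t)\|_{\dot H^{\sigma_c}}\gtrsim\lambda_n^{\omega-\kappa}.$$

All three tend to infinity as $t\to T$. This proves Theorem 3.1. ∎

## 7. Regularity for $\kappa>\beta-1$: Proof of Theorem 3.2

Let $\Delta_j$, $j\ge-1$, be the inhomogeneous Littlewood–Paley blocks. Since $\gamma>0$, Bernstein's inequality gives

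$$\|\nabla S_{2^j}u\|_\infty\lesssim2^{j\gamma}\|\nabla\theta\|_\infty,\qquad\|\Delta_ju\|_2\lesssim2^{j\gamma}\|\Delta_j\theta\|_2.$$

Use Bony's decomposition, $\nabla\cdot u=0$, and the usual first-order commutator estimate [3, Chapter 2]. For a fixed integer $j_0$,

$$|\langle\Delta_j(u\cdot\nabla\theta),\Delta_j\theta\rangle|\lesssim\|\nabla\theta\|_\infty\|\Delta_j\theta\|_2\sum_{i\ge j-j_0}2^{i\gamma}\|\Delta_i\theta\|_2.$$

Multiply by $2^{2jm}$, with $m\ge1$, and sum in $j$. In the dyadic form of the Sobolev norms,

$$\frac d{dt}\|\theta\|_{H^m}^2+c_m\nu\|\theta\|_{H^{m+\kappa/2}}^2\lesssim\|\nabla\theta\|_\infty\|\theta\|_{H^{m+\gamma/2}}^2+\|\theta\|_{H^m}^2+\|f\|_{H^m}\|\theta\|_{H^m}.$$

Since $\gamma<\kappa$, interpolation and Young's inequality bound the first term on the right by a small multiple of the dissipative term plus

$$C\|\nabla\theta\|_\infty^{\kappa/(\kappa-\gamma)}\|\theta\|_{H^m}^2.$$

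Gronwall's inequality finishes the proof. ∎

## Appendix A. Proof of Lemma 2.1

There are countably many triples $(p_j)$. For each triple and each sign, the equation $\sum_j\Omega(p_j(z))=\pm D_0(z)$ is real analytic off a finite set. It therefore holds either on a null set or identically. Suppose that it holds identically. No $p_j$ is the zero polynomial, since otherwise the left side would vanish identically.

Suppose $p_2$ has a zero of order $m$ at $z_0\notin\{0,1\}$. Then $p_1$ and $p_3$ do not vanish at $z_0$, so the identity shows that $\Omega(p_2)$ is smooth near $z_0$. Its modulus is comparable to $|z-z_0|^{m\gamma}$. Its leading Taylor term is thus a homogeneous polynomial in $z-z_0$ and its conjugate, of degree $m\gamma$, with no zero on the unit circle. The winding number of such a polynomial is at most $m\gamma$. But $\Omega(p_2)$ has winding number $m>m\gamma$, a contradiction. The same argument applies to $p_3$.

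Hence each $p_j$ is a constant times $z^i(z-1)^{i'}$. Write $p_j=gq_j$, where $g$ has this form and the $q_j$ are pairwise coprime polynomials with sum zero.

The Mason–Stothers theorem states that three pairwise coprime polynomials with sum zero, not all constant, have degrees less than the number of distinct roots of their product. Thus either the $q_j$ are constant, or, after absorbing a constant into $g$, they are a permutation of $(1,z-1,-z)$.

The function $\Omega$ is multiplicative on $\mathbb C$. In the first case $D_0$ would be a constant multiple of $\Omega(g)$. This is impossible, because $D_0$ vanishes at $e^{i\pi/3}$ and does not vanish identically. In the second case $\Omega(g)\equiv\pm1$, and so $g=\pm1$. ∎

## References

1. A. Agrachev, A. Sarychev, *Navier–Stokes equations: controllability by means of low modes forcing*, J. Math. Fluid Mech. 7 (2005).
2. L. Alpöge, T. Buckmaster, M. P. Coiculescu, *Extending the Córdoba–Martínez-Zoroa IPM blow-up to uniformly space-time smooth forcing*, arXiv:2609.16470.
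3. H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.
4. *Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime*, as cited in arXiv:2508.15708.
5. L. Caffarelli, A. Vasseur, *Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation*, Ann. of Math. 171 (2010).
6. D. Chae, P. Constantin, D. Córdoba, F. Gancedo, J. Wu, *Generalized surface quasi-geostrophic equations with singular velocities*, Comm. Pure Appl. Math. 65 (2012).
7. D. Chae, I.-J. Jeong, S.-J. Oh, *Illposedness via degenerate dispersion for generalized surface quasi-geostrophic equations with singular velocities*, arXiv:2308.02120.
8. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).
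9. P. Constantin, G. Iyer, J. Wu, *Global regularity for a modified critical dissipative quasi-geostrophic equation*, Indiana Univ. Math. J. 57 (2008).
10. D. Córdoba, L. Martínez-Zoroa, *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, preprint, 2024.
11. D. Córdoba, L. Martínez-Zoroa, F. Zheng, *Finite time blow-up for the hypodissipative Navier Stokes equations with a force in $L^1_tC^{1,\epsilon}_x\cap L^\infty_tL^2_x$*, preprint, 2024.
12. T. Y. Hou, X. Qin, Y. Sire, Y. Wu, *Self-similar blow-up profile for the one-dimensional reduction of generalized SQG with infinite energy*, arXiv:2603.11301.
13. M. S. Jolly, A. Kumar, V. R. Martinez, *On the existence, uniqueness, and smoothing of solutions to the generalized SQG equations in critical Sobolev spaces*, Comm. Math. Phys. 387 (2021).
14. A. Kiselev, F. Nazarov, A. Volberg, *Global well-posedness for the critical 2D dissipative quasi-geostrophic equation*, Invent. Math. 167 (2007).
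15. A. Kiselev, L. Ryzhik, Y. Yao, A. Zlatoš, *Finite time singularity formation for the modified SQG patch equation*, arXiv:1508.07613.
16. A. Kumar, *Asymptotic study of supercritical generalized SQG equations in critical Sobolev spaces*, arXiv:2605.13176.
17. M. S. Longuet-Higgins, A. E. Gill, *Resonant interactions between planetary waves*, Proc. Roy. Soc. London A 299 (1967).
18. C. Miao, L. Xue, *Global well-posedness for a modified critical dissipative quasi-geostrophic equation*, J. Differential Equations 252 (2012).
19. OpenAI, *Finite time blowup for Navier–Stokes*, preprint, 2026; see also Z. Lei, X. Ren, arXiv:2611.41379.
20. L. Silvestre, finite time singularities for SQG on $\mathbb T^2$, as reported in arXiv:2612.35286.
21. T. Tao, *Finite time blowup for an averaged three-dimensional Navier–Stokes equation*, J. Amer. Math. Soc. 29 (2016).
22. F. Zheng, *Finite-time blowup of the IPM equation from smooth initial data without forcing*, arXiv:2610.06544.
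23. A. Zlatoš, *Local regularity and finite time singularity for the generalized SQG equation on the half-plane*, arXiv:2305.02427.
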